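# Coarse median spaces of finite rank have exact models and cubical hulls

Claude

*Autonomous unpublished manuscript*

**Abstract.** Niblo, Wright and Zhang proved that a coarse four-point identity yields median algebra approximations of all finite sets, with an error depending on the number of points. We prove that in finite rank the error is independent of the number of points: a single exact median algebra models the whole space. If the approximations must also preserve the rank, the optimal error is linear in the number of points, in every rank at least two. We also prove that in every quasigeodesic coarse median space of rank $n$, convex hulls of finite sets are quasi-isometric to CAT(0) cube complexes of dimension at most $n$. In infinite rank the error can be forced to grow.

## 1. Introduction

Let $(X,d)$ be a metric space with a ternary operation $\mu$. A map $\lambda$ from a ternary algebra $(\Pi,m)$ to $X$ is an *$\varepsilon$-quasimorphism* if
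$$d\big(\lambda m(x,y,z),\mu(\lambda x,\lambda y,\lambda z)\big)\le\varepsilon\quad\text{for all }x,y,z.$$
An *$\varepsilon$-approximation* of a finite set $A\subset X$ consists of a finite median algebra $\Pi$, an $\varepsilon$-quasimorphism $\lambda:\Pi\to X$, and a map $\pi:A\to\Pi$ with $d(\lambda\pi a,a)\le\varepsilon$. We may assume that $\pi A$ generates $\Pi$.

Following Bowditch [B1], $X$ is a *coarse median space* if there are $K$ and $H:\mathbb N\to[0,\infty)$ such that:

- $d(\mu(a,b,c),\mu(a',b',c'))\le K\big(d(a,a')+d(b,b')+d(c,c')+1\big)$;
- every set of at most $p$ points has an $H(p)$-approximation.

It has *rank at most $n$* if, for some $H$, the approximations can be chosen of rank at most $n$. After a bounded perturbation, $\mu$ is symmetric and $\mu(a,a,b)=a$. We assume this in Sections 2–6. We call $X$ *quasigeodesic* if, for some $q$, any $x,y$ are joined by at most $q\,d(x,y)+q$ steps of length at most $q$.

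Put $\mu(a_1;x)=a_1$ and $\mu(a_1,\dots,a_k;x)=\mu(\mu(a_1,\dots,a_{k-1};x),a_k,x)$. If $X$ has rank at most $n$, where $n\ge1$, put $\nu=\max(n,2)$. The *coarse convex hull* of $S\subset X$ is
$$\operatorname{Hull}S=\{\mu(a_1,\dots,a_\nu;x):a_i\in S,\ x\in X\}.$$

### Previous results

The main theorem of Niblo, Wright and Zhang [NWZ, Theorem 3.1] says that the approximation axiom can be replaced by requiring symmetry, $\mu(a,a,b)=a$, and
$$\mu(\mu(a,b,c),b,e)=\mu(a,b,\mu(c,b,e))$$
to hold up to bounded error. They also characterise rank intrinsically [NWZ, Theorems 4.11 and 4.12]. Their $H(p)$ comes from rewriting identities in the free median algebra on $p$ generators. Their rank reduction then applies an affine function to the error up to $2^p$ times.

For general coarse median spaces, Zeidler [Z, Theorem 6.2] placed each finite set in a quasi-isometrically embedded finite median metric space. The constants depend on $p$, and the model need not fill the hull. Bowditch [B2] showed that hulls are uniformly coarsely convex in finite rank.

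To my knowledge, all stronger results need extra hypotheses.

- Hulls of finite sets are quasi-isometric to CAT(0) cube complexes in hierarchically hyperbolic spaces, by Behrstock, Hagen and Sisto [BHS, Theorem 2.1]. Bowditch [B2, Theorem 1.3] extended this to spaces with suitable projections to hyperbolic spaces. See [D, P, AH] for refinements in the hierarchical setting.
- Haettel, Hoda and Petyt [HHP] proved a uniform Helly theorem and constructed coarsely injective metrics for hierarchically hyperbolic spaces.
- Spaces with cubical hulls are called *locally quasicubical* [DZ] or *strong coarse median* [PZ]. Petyt and Zalloum [PZ] describe this as "a seemingly much stronger property" than Bowditch's. Assuming it, they construct a coarsely injective median algebra quasi-isometric to the space.

### New results

In Theorems A–C, $X$ is any coarse median space of rank at most $n$. A *constant* depends only on $K,H,n$, and on $q$ when $X$ is quasigeodesic.

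**Theorem A.** *Let $M$ be the free median algebra on the set $X$.*

1. *The identity of $X$ extends to a $C$-quasimorphism $\lambda:M\to X$, for a constant $C$. In particular, every finite subset of $X$ has a $C$-approximation.*
2. *If $X$ is quasigeodesic, then $M$ has a coarsely injective graph metric $\sigma$ for which $\lambda$ is a quasi-isometry and*
$$\sigma\big(m(f_1,f_2,f_3),m(g_1,g_2,g_3)\big)\le\max_i\sigma(f_i,g_i).\tag{1}$$
*If a group $\Gamma$ acts on $X$ by isometries that are quasimorphisms with a common error, then $\sigma$ can be chosen $\Gamma$-invariant.*

*Coarsely injective* means that, for some $\delta$, any balls $B(x_i,r_i+\delta)$ with $\sigma(x_i,x_j)\le r_i+r_j$ for all $i,j$ have a common point.

**Theorem B.** *Every set of $p$ points of $X$ has a $Cp$-approximation of rank at most $n$, for a constant $C$.*

*For each $n\ge2$ this is sharp. There are a median graph of coarse median rank $n$ and $c>0$ such that every function $H$ witnessing rank at most $n$ satisfies $H(p)\ge cp$ for large $p$.*

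So the $O(\log p)$ error in Gromov's tree approximation lemma does not extend to higher rank.

**Theorem C.** *Let $X$ be quasigeodesic. For each $p$ there is $\kappa=\kappa(p,K,H,n,q)$ with the following property. For every set $A$ of $p$ points, there are a finite CAT(0) cube complex $Q$ of dimension at most $n$ and a map $Q^{(0)}\to X$ which is a $\kappa$-quasimorphism and a $(\kappa,\kappa)$-quasi-isometric embedding, and whose image is within Hausdorff distance $\kappa$ of $\operatorname{Hull}A$.*

Thus every quasigeodesic coarse median space of finite rank is locally quasicubical. This hypothesis in [DZ, PZ], and the hypothesis of quasicubical intervals in [HHP], hold automatically for such spaces.

**Theorem D.** *There are a quasigeodesic coarse median space of infinite rank and $c>0$ such that every admissible $H$ satisfies $H(p)\ge cp/\log p$ for large $p$.*

So finite rank cannot be dropped from Theorem A. Theorem A also has the following consequence for groups.

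**Corollary E.** *A finitely generated group with a coarsely equivariant coarse median of finite rank acts properly and coboundedly on an injective metric space. It is therefore semihyperbolic, has soluble conjugacy problem, and has finitely many conjugacy classes of finite subgroups.*

Indeed, the group acts properly and coboundedly on $(M,\sigma)$. Such an action on a coarsely injective space has these consequences, as explained in [HHP] using work of Lang and of Alonso and Bridson.

## 2. Median algebras and a transfer principle

A *wall* of a median algebra is a partition into two nonempty convex sets, called *halfspaces*. Two walls, or their halfspaces, *cross* if all four intersections of sides are nonempty. We use the following standard facts [B3].

- **Separation.** Disjoint nonempty convex sets are separated by a wall.
- **Helly.** Finitely many pairwise intersecting convex sets have a common point.
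- The rank is the largest number of pairwise crossing walls. It does not increase under homomorphic images. Finitely generated median algebras are finite.
- If $W$ is a finite set of walls of $Y$, the image $Y/W$ of $Y\to\{0,1\}^W$ is the vertex set of a CAT(0) cube complex. Its walls are exactly $W$, and its edge metric counts separating walls.

The iterated median $m(a_1,\dots,a_k;x)$ lies in $\operatorname{conv}\{a_i\}$. A halfspace missing $x$ contains it if and only if it contains every $a_i$. In particular, it equals $x$ exactly when $x\in\operatorname{conv}\{a_i\}$.

Given a base point $o$, write $x\le y$ if $m(o,x,y)=x$. Equivalently, every halfspace that misses $o$ and contains $x$ also contains $y$.

**Lemma 2.1.** *The following hold in median algebras of rank at most $n$.*

*(a) $m(a_1,\dots,a_k;o)=m(a_{i_1},\dots,a_{i_\nu};o)$ for some indices $i_1,\dots,i_\nu$, possibly repeated.*

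*(b) There is a median term $J(g_1,\dots,g_k)$, which also involves variables $o$ and $a_{ij}=a_{ji}$, with the following property. Suppose $g_i\le a_{ij}$ for all $i,j$. Then a halfspace missing $o$ contains $J$ if and only if it contains some $g_i$. Moreover, $J(g_1,\dots,g_k)=J(g_{i_1},\dots,g_{i_\nu})$ for some indices.*

*Proof.* (a) (Compare [SW].) Take a minimal nonempty subfamily giving the same value, and suppose it has at least three members. For each member, some halfspace misses it and $o$ but contains all the other members. These halfspaces cross pairwise, so there are at most $n$ members.

(b) Helly's property in the free median algebra on the $a_{ij}$ gives a term $b$ lying in $\operatorname{conv}\{a_{i1},\dots,a_{ik}\}$ for every $i$. Then $g_i\le b$ for all $i$, and $J=m(g_1,\dots,g_k;b)$ has the stated halfspace property.

Take a minimal nonempty subfamily with the same $J$, and suppose it has at least two members. Each member $g_i$ lies in a halfspace $h_i$ missing $o$ and the other members. Since $a_{ij}\in h_i\cap h_j$, these halfspaces cross pairwise. ∎

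Let $X_1,X_2,\dots$ be coarse median spaces with the same $K,H,n$, and let $\omega$ be a nonprincipal ultrafilter. Let $G$ be the quotient of $\prod X_i$ that identifies $(x_i)$ with $(y_i)$ when $\lim_\omega d(x_i,y_i)<\infty$. The ternary operations descend to $G$.

Given finitely many elements of $G$, approximate their representatives in each $X_i$. The approximating algebras, with their marked generators, have only finitely many isomorphism types. So $\omega$-almost all of them equal a single $\Pi$, and the quasimorphisms define a homomorphism $\Pi\to G$ whose image contains the given elements. Hence **$G$ is a median algebra of rank at most $n$.**

A *positive formula* is a finite combination, using "and" and "or", of equations between median terms. It holds in $X$ *with error $r$* if it holds when each equation $s=t$ is read as $d(s,t)\le r$.

**Lemma 2.2 (transfer).** *Let $\Phi,\Psi$ be positive formulas such that $\Phi\Rightarrow\Psi$ in all median algebras of rank at most $n$. For every $r$ there is $r'=r'(r,\Phi,\Psi,K,H,n)$ such that every tuple in $X$ satisfying $\Phi$ with error $r$ satisfies $\Psi$ with error $r'$.*

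*Proof.* Counterexamples for $r'=1,2,\dots$ would give a tuple in $G$ satisfying $\Phi$ but not $\Psi$. ∎

This is a version of the familiar principle that median identities hold coarsely [Z, NWZ]. We only apply it to formulas whose size is bounded in terms of $n$.

**Lemma 2.3** (compare [B2]). *If $x,y$ are within $r$ of $\operatorname{Hull}S$, then $\mu(x,y,z)$ is within $r'$ of $\operatorname{Hull}S$ for every $z$, where $r'$ depends only on $r,K,H,n$.*

*Proof.* In a median algebra, suppose $x=m(a_1,\dots,a_\nu;x')$ and $y=m(a_{\nu+1},\dots,a_{2\nu};y')$. Then $w=m(x,y,z)$ lies in $\operatorname{conv}\{a_i\}$. By Lemma 2.1(a), $w=m(a_{i_1},\dots,a_{i_\nu};w)$ for some indices. Apply transfer. ∎

## 3. Uniform Helly and separation theorems

To handle large families we must prevent errors from accumulating. The next lemma does this by reducing all comparisons to two steps. It combines the sample compression argument of Littlestone and Warmuth with minimax duality, in the spirit of Alon and Kleitman's proof of the $(p,q)$-theorem.

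Fix $N=N(\nu)$ with $(\nu N)^\nu2^{\nu-N}<1$.

**Lemma 3.1.** *Let $E$ be a finite nonempty set and $\to$ a relation on $E^\nu$. Suppose that for any $y_1,\dots,y_N\in E^\nu$ there is $y\in E^\nu$, whose entries are among those of the $y_i$, with $y\to y_i$ for all $i$. Then there is $y^*$ such that every $z\in E^\nu$ satisfies $y^*\to y\to z$ for some $y$.*

*Proof.* We claim that for every probability measure $P$ on $E^\nu$, some $y$ satisfies $P\{z:y\to z\}>1/2$.

Suppose not, and sample $y_1,\dots,y_N$ independently from $P$. There are $(\nu N)^\nu$ ways to choose the positions from which the entries of $y$ are read. For each choice, at least $N-\nu$ samples are independent of $y$. So that choice satisfies $y\to y_i$ for all $i$ with probability at most $2^{\nu-N}$. Some choice always does, which contradicts the choice of $N$.

By the minimax theorem, there is a probability measure $P'$ with $P'\{y:y\to z\}>1/2$ for every $z$. By the claim, there is $y^*$ with $P'\{y:y^*\to y\}>1/2$. These two sets intersect. ∎

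**Proposition 3.2.** *There is a constant $r_0$ with the following property. For any finite family $\mathcal S$ of pairwise intersecting nonempty finite subsets of $X$, some point is within $r_0$ of $\operatorname{Hull}S$ for all $S\in\mathcal S$.*

*Proof.* Fix $o\in X$, and write $x\le_cy$ if $d(\mu(o,x,y),x)\le c$. Below, $c_1,\dots,c_4$ are constants.

*Step 1.* For $S\in\mathcal S$ and $y,z\in S^\nu$, write $y\to z$ if $\mu(y;o)\le_{c_1}\mu(z;o)$. By Lemma 2.1(a) and transfer, the hypothesis of Lemma 3.1 holds for a suitable $c_1$. Let $y_S$ be the tuple it provides, and put $g_S=\mu(y_S;o)$. Taking $z=(a,\dots,a)$ and transferring transitivity of $\le$ gives
$$g_S\le_{c_2}a\qquad\text{for all }a\in S.$$

*Step 2.* Choose $a_{ST}=a_{TS}\in S\cap T$ for all $S,T\in\mathcal S$. For $y=(S_1,\dots,S_\nu)\in\mathcal S^\nu$, let $j(y)$ be the term $J(g_{S_1},\dots,g_{S_\nu})$, evaluated in $X$ using the points $a_{S_iS_k}$. Write $y\to z$ if $j(z)\le_{c_3}j(y)$.

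By Step 1, Lemma 2.1(b) and transfer, Lemma 3.1 applies for a suitable $c_3$. Let $y^*=(S_1,\dots,S_\nu)$ be the tuple it provides, and put $x=j(y^*)$. Taking $z=(S,\dots,S)$ and using transfer gives
$$g_S\le_{c_4}x\qquad\text{for all }S\in\mathcal S.$$

*Step 3.* Fix $S$. Suppose first that the relations
$$g_S=m(y_S;o)\le x=J(g_{S_1},\dots,g_{S_\nu}),\qquad g_{S_i}\le a_{S_iS_k},\qquad g_{S_i}\le a_{SS_i}$$
hold exactly in a median algebra of rank at most $n$. Let $h$ be a halfspace containing the entries of $y_S$ and all the $a_{SS_i}$. If $o\notin h$, then $g_S\in h$ gives $x\in h$. If $o\in h$, then every $g_{S_i}$ lies in $h$, so again $x\in h$.

Thus $x$ lies in the convex hull of these $2\nu$ points. By Lemma 2.1(a), $x=m(b_1,\dots,b_\nu;x)$ for some $\nu$ of them. In $X$, the displayed relations hold with constant error and all $2\nu$ points belong to $S$. Transfer finishes the proof. ∎

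**Proposition 3.3.** *For every $r$ there is $R=R(r,K,H,n)$ such that, whenever $d(x,y)>R$, there are $U,V\subset X$ with*
$$d\big(x,\operatorname{Hull}(X\setminus U)\big)>r,\qquad d\big(y,\operatorname{Hull}(X\setminus V)\big)>r,\qquad d(\operatorname{Hull}U,\operatorname{Hull}V)>r.$$

*Proof.* Otherwise there are counterexamples $x_i,y_i\in X_i$ with $d(x_i,y_i)\to\infty$. They define distinct points $x,y\in G$. The interval $[x,y]$ is a distributive lattice with least element $x$.

Choose $u<v$ in this lattice so that $[u,v]$ has least possible rank. Then $[u,v]$ is totally ordered. Indeed, if $a,b\in[u,v]$ were incomparable, then
$$[a\wedge b,a\vee b]\cong[a\wedge b,a]\times[a\wedge b,b]$$
with both factors nontrivial, and each factor would have smaller rank than $[u,v]$.

The map $\rho(z)=m(u,v,z)$ is a homomorphism $G\to[u,v]$ with $\rho(x)=u$ and $\rho(y)=v$. Choose representatives $(u_i)$ and $(v_i)$. Put $\rho_i(z)=\mu(u_i,v_i,z)$ and $s_i=d(u_i,v_i)/(2K+2)$, so that $\lim_\omega s_i=\infty$. Define
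$$U_i=\{z:d(\rho_iz,u_i)\le s_i\},\qquad V_i=\{z:d(\rho_iz,v_i)\le s_i\}.$$
One of the three inequalities must fail for $\omega$-almost all $i$.

If the first fails, then $x$ lies in the convex hull of finitely many $a\in G$ with $\rho(a)>u$. Since $[u,v]$ is totally ordered, this gives $\rho(x)>u$, a contradiction. The second inequality is symmetric.

If the third fails, then two finite subsets of $G$, represented in the $U_i$ and the $V_i$ respectively, have intersecting convex hulls. By the total order, there are $a_i\in U_i$ and $b_i\in V_i$ with $\rho(b)\le\rho(a)$. This says $m(u,\rho a,\rho b)=\rho b$. Hence $d(u_i,\rho_ib_i)\le Ks_i+O(1)$ along $\omega$, and so
$$(2K+2)s_i=d(u_i,v_i)\le(K+1)s_i+O(1).$$
This is again a contradiction. ∎

## 4. The exact model

### Proof of Theorem A(1)

We use the standard description of the free median algebra $M$ by linked families of sets. For $S\subset X$, extend the indicator function of $S$ to a homomorphism $M\to\{0,1\}$, and let $\widehat S$ be the preimage of $1$. The assignment $S\mapsto\widehat S$ preserves inclusions and complements. So, for each $f\in M$, the sets $S$ with $f\in\widehat S$ are nonempty and intersect pairwise.

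Call $x\in X$ an *$r$-centre* of $f$ if $d(x,\operatorname{Hull}S)\le r$ whenever $f\in\widehat S$.

If $f$ lies in the subalgebra generated by a finite set $A$, then $f\in\widehat S$ if and only if $f\in\widehat{S\cap A}$. By Proposition 3.2, every $f$ therefore has an $r_0$-centre $\lambda f$. For $x\in X$ we choose $\lambda x=x$.

**Lemma 4.1.** *For every $r\ge r_0$ there is $R_r=R_r(K,H,n)$ with the following property. If $x,y$ are $r$-centres of $f,g$ and $d(x,y)>R_r$, then there are halfspaces $h\ni f$ and $h'\ni g$ of $M$ with $d(\lambda h,\lambda h')>r$. In particular, any two $r$-centres of one element are within $R_r$ of each other.*

*Proof.* Apply Proposition 3.3 with $r+2r_0$. Its first two inequalities force $f\in\widehat U$ and $g\in\widehat V$. Its third gives $d(\lambda\widehat U,\lambda\widehat V)>r$. ∎

If $m(f_1,f_2,f_3)\in\widehat S$, then two of the $f_i$ lie in $\widehat S$. By Lemma 2.3, $\mu(\lambda f_1,\lambda f_2,\lambda f_3)$ is an $r$-centre of $m(f_1,f_2,f_3)$, for a constant $r\ge r_0$. By Lemma 4.1, $\lambda$ is an $R_r$-quasimorphism. Restricting $\lambda$ to the subalgebra generated by a finite set gives an approximation of that set. This proves Theorem A(1). ∎

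The algebra $M$ usually has infinite rank. The rank of $X$ survives in the following form.

**Lemma 4.2.** *There is a constant $r_1\ge r_0$ with the following property. Let $C_i^0,C_i^1$, for $0\le i\le n$, be convex subsets of a subalgebra of $M$, such that sets with different subscripts intersect. Then for some $i$ there are $f\in C_i^0$ and $g\in C_i^1$ with $d(\lambda f,\lambda g)\le r_1$.*

*Proof.* By Helly's property, choose $z_e\in\bigcap_iC_i^{e_i}$ for each $e\in\{0,1\}^{n+1}$. Let $Z_i^j$ list the $z_e$ with $e_i=j$. Define
$$f_i=m(Z_i^0;z_{(1,\dots,1)})\in C_i^0,\qquad g_i=m(Z_i^1;f_i)\in C_i^1.$$

Now consider an arbitrary family $(z_e)$ in a median algebra of rank at most $n$. For some $i$, the sets $\operatorname{conv}Z_i^0$ and $\operatorname{conv}Z_i^1$ meet, since otherwise separation gives $n+1$ pairwise crossing walls. For this $i$ we have $f_i\in\operatorname{conv}Z_i^1$, so $f_i=g_i$.

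Transfer the statement "$f_i=g_i$ for some $i$" to the points $\lambda z_e$. Since $\lambda$ is a quasimorphism and the terms have bounded size, the lemma follows. ∎

### The upper bound in Theorem B

Let $F\subset M$ be generated by a set $A$ of $p$ points. Call a wall of $F$ *thick* if the $\lambda$-images of its sides are more than $r_1$ apart, and let $W$ be the set of thick walls. By Lemma 4.2, $F/W$ has rank at most $n$.

Let $f,g$ lie in one fibre of $F\to F/W$. Consider the halfspaces containing $g$ but not $f$. The maximal ones span a cube at $f$. Move to the opposite corner of this cube and repeat. This gives the normal cube path $f=f_0,\dots,f_k=g$ of [NR]. The walls separating $f_{j-1}$ from $f_j$ cross pairwise, and none is thick.

The number $k$ is the size of a longest chain of these halfspaces. A halfspace of $F$ is determined by its trace on $A$, which is nonempty and proper. Hence $k\le p-1$.

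Suppose $d(\lambda f_{j-1},\lambda f_j)>R_{r_1}$. The two halfspaces from Lemma 4.1 are disjoint, so they induce non-crossing walls of $F$ separating $f_{j-1}$ from $f_j$. These walls must coincide, and then this wall is thick, a contradiction.

Hence $d(\lambda f,\lambda g)\le(p-1)R_{r_1}$. Composing $\lambda$ with any section of $F\to F/W$ gives an approximation of $A$ with error at most $C+(p-1)R_{r_1}$, where $C$ is the constant of Theorem A(1). ∎

### The metric in Theorem A(2)

From here to the end of Section 6, $X$ is quasigeodesic. Let $\Gamma$ be as in Theorem A(2). We allow constants to depend on the error of its action, and for Theorem C we take $\Gamma$ trivial.

The action extends to an action by automorphisms of $M$. For $\gamma\in\Gamma$, the set $\gamma\operatorname{Hull}S$ lies in a uniform neighbourhood of $\operatorname{Hull}\gamma S$. So $\gamma\lambda f$ is an $r$-centre of $\gamma f$ for a constant $r$, and Lemma 4.1 bounds $d(\gamma\lambda f,\lambda\gamma f)$.

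Put
$$E=\{(\gamma f,\gamma g):\gamma\in\Gamma,\ d(\lambda f,\lambda g)\le\max(q,r_1)\}.$$
There is a constant $r_2\ge r_0$ with $d(\lambda f,\lambda g)\le r_2$ for all $(f,g)\in E$. Let $T$ be the subalgebra of $M\times M$ generated by $E$. It is a reflexive, symmetric, $\Gamma$-invariant relation. Let $\sigma$ be the path metric of the graph it defines.

If $d(\lambda f,\lambda g)>R_{r_2}$, take $h,h'$ from Lemma 4.1. The complement of $h\times h'$ contains $E$. It is also a subalgebra, because any two majorities among three indices intersect. Hence $(f,g)\notin T$. Since also $(f,\lambda f)\in E$ for every $f$, we obtain
$$d(\lambda f,\lambda g)\le R_{r_2}\,\sigma(f,g),\qquad\sigma(f,g)\le q\,d(\lambda f,\lambda g)+q+2.$$
So $\lambda$ is a quasi-isometry.

Taking medians of three paths step by step proves (1). It follows from (1) that the closed neighbourhoods $N_j(C)$ of a convex set $C$ are convex. Coarse injectivity is proved at the end of Section 6.

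## 5. Selecting walls in an interval

For halfspaces $h\subseteq h'$ of $M$, put
$$\tau(h,h')=\sigma(h,M\setminus h')-1\ge0.$$
If $h\subseteq h'\subseteq h''$, every path from $h$ to $M\setminus h''$ contains an edge leaving $h'$. Therefore
$$\tau(h,h'')\ge\tau(h,h')+\tau(h',h'').\tag{2}$$

Write $h\ll h'$ if $h\subseteq h'$ and $\tau(h,h')\ge1$. This is a strict partial order, and we call its chains *sparse*. The ends of an edge are separated by at most one member of a sparse chain. Lemma 4.2, applied to the sets $h_i$ and $M\setminus h_i'$, gives:

> **(∗)** There are no $n+1$ pairs $h_i\ll h_i'$ such that halfspaces from different pairs always cross.

A *ruler of length $L\ge1$* is a chain $h_0\subset\dots\subset h_L$ with $\tau(h_i,h_j)=j-i$ for all $i\le j$. A *subruler* is a consecutive subchain. A halfspace $w$ *hits* the ruler if $h_0\subseteq w\subseteq h_L$. Two rulers are *transverse* if every member of one crosses every member of the other. For rulers $e,e'$, write $e<e'$ if the last member of $e$ is contained in the first member of $e'$. This is a strict partial order.

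**Lemma 5.1.** *If $C,C'$ are nonempty convex sets with $\sigma(C,C')>L$, then there is a ruler of length $L$ with $C\subseteq h_0$ and $C'\cap h_L=\emptyset$.*

*Proof.* Let $t=\sigma(C,C')$. By separation, choose $h_0\supseteq C$ disjoint from $N_{t-1}(C')$. For $1\le i\le t-1$, successively choose $h_i\supseteq N_1(h_{i-1})$ disjoint from $N_{t-1-i}(C')$. Then $\tau(h_{i-1},h_i)\ge1$ and $\tau(h_0,h_{t-1})\le t-1$. By (2) this chain is a ruler, and we truncate it. ∎

Let $\mathcal H(a,b)$ be the set of halfspaces containing $a$ but not $b$. Any two of them are nested or cross.

**Lemma 5.2.** *Take $j$ rulers in $\mathcal H(a,b)$ whose lengths are divisible by $4^{j-1}$. They have subrulers, each shorter by the factor $4^{j-1}$, any two of which are transverse or comparable under $<$.*

*Proof.* Process each ordered pair $(e,e')$ in turn, and let $h,h'$ be the current middle members. If $h\subseteq h'$, keep the lower half of $e$ and the upper half of $e'$. Then $e<e'$. Otherwise keep the upper half of $e$ and the lower half of $e'$. Then no member of $e$ is contained in a member of $e'$. Both conclusions persist under shortening, and each ruler is halved $2(j-1)$ times. ∎

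The next proposition is a coarse form of Dilworth's theorem.

**Proposition 5.3.** *There is $L_0=L_0(n)$ with the following property. For all $a,b\in M$, there is $W(a,b)\subset\mathcal H(a,b)$ which is a union of at most $n(n+1)/2$ sparse chains and which hits every ruler of length $L_0$ in $\mathcal H(a,b)$.*

*Proof.* All rulers in this proof lie in $\mathcal H(a,b)$. For $k=n,n-1,\dots,0$ we construct a set of halfspaces $W_k$ and an integer $L_k$ satisfying:

> **(I$_k$)** There are no $k+1$ pairwise transverse rulers of length at least $L_k$, none of which is hit by $W_k$.

By (∗), we can start with $W_n=\emptyset$ and $L_n=1$. We will obtain $W_{k-1}$ by adding at most $k$ sparse chains to $W_k$. Then $W(a,b)=W_0$ is as required.

Assume (I$_k$) with $k\ge1$. Put
$$c=4^{(k+1)(k+3)-1},\qquad\ell=cL_k,\qquad L_{k-1}=2\ell+6c\ell.$$
Repeat the following for as long as possible. Choose a family of $k$ pairwise transverse rulers of length $L_{k-1}$, none of which is hit by $W_k$ or by a halfspace already added. Call one of them the *leader*, and add its middle halfspace.

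**Claim.** Among any $k+1$ added halfspaces, two are comparable under $\ll$.

Given the claim, Dilworth's theorem partitions the halfspaces added so far into at most $k$ sparse chains. Each chain has at most $\sigma(a,b)$ members. So the process stops, and at that point (I$_{k-1}$) holds.

To prove the claim, let $w_0,\dots,w_k$ be added halfspaces, listed in order of addition. Cut the leader of the $s$-th family into consecutive subrulers
$$A_s<B_s<C_s<D_s$$
of lengths $3c\ell,\ell,\ell,3c\ell$. Then $w_s$ is the common end of $B_s$ and $C_s$.

Apply Lemma 5.2 to these pieces together with all the non-leaders, which is $(k+1)(k+3)$ rulers in total. Keep the same names for the shortened rulers. They all have length at least $L_k$, and none is hit by $W_k$. By (I$_k$) and Dilworth's theorem, they split into $k$ chains under $<$.

In each family, the $k-1$ non-leaders occupy different chains. The four pieces of the leader are transverse to them, so all four lie in the remaining chain. There are $k+1$ families. Hence for some $s<t$, the eight pieces of leaders $s$ and $t$ lie in one chain.

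If $C_s<B_t$, then $w_s\ll w_t$. If $C_t<B_s$, then $w_t\ll w_s$. Suppose that neither holds. Then
$$A_t<B_t<C_s\qquad\text{and}\qquad B_s<C_t<D_t.$$
The shortened rulers $A_t$ and $D_t$ have length $3\ell$. The value of $\tau$ from the start of $B_s$ to the end of $C_s$ is at most $2\ell$. By (2), neither $A_t$ nor $D_t$ lies between $B_s$ and $C_s$. Thus
$$A_t<B_s<C_s<D_t.$$
So $w_s$ hits leader $t$, which contradicts the choice of that leader. ∎

## 6. Cubulating hulls

### Proof of Theorem C

Let $A\subset X$ have $p$ points, and put $Y=\operatorname{conv}A\subset M$.

**Step 1: a first cubulation.** Let $W$ be the set of walls arising from $\bigcup_{a,b\in A}W(a,b)$. After discarding repetitions, it is a disjoint union of at most $P=p^2n(n+1)/2$ finite sparse chains. All these walls cut $Y$. By Helly's property they remain distinct in $Y$, and they cross in $Y$ exactly when they cross in $M$.

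Suppose $x,y\in Y$ and $\sigma(x,y)>L_0$. Lemma 5.1 gives a ruler of length $L_0$ separating $x$ from $y$. Every halfspace meeting $Y$ meets $A$, so this ruler lies in $\mathcal H(a,b)$ for some $a,b\in A$. It is hit by $W(a,b)$. Thus the fibres of $Y\to Y/W$ have diameter at most $L_0$.

Now let $W'\subseteq W$ be any subset for which the fibres of $Y\to Y/W'$ have diameter at most an integer $D$. Let $d_{W'}$ count separating walls in $W'$. Then
$$\Big\lfloor\frac{\sigma(x,y)}{D+1}\Big\rfloor\le d_{W'}(x,y)\le P\,\sigma(x,y)\qquad(x,y\in Y).\tag{3}$$
The upper bound follows from sparseness.

For the lower bound, build a $\sigma$-geodesic $(x_i)$ from $x$ to $y$ with $x_{i+1}\in[x_i,y]$. To do so, take a neighbour $z$ of $x_i$ closer to $y$ and put $x_{i+1}=m(x_i,z,y)$. By (1), this is again a neighbour closer to $y$. The geodesic stays in $Y$ and crosses each wall at most once. Each subpath of length $D+1$ crosses a wall of $W'$, which proves (3).

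**Step 2: reducing the dimension to $n$.** Fix $n+1$ of the chains, say $V_0,\dots,V_n$. A *grid of shape* $(s_0,\dots,s_n)\in\{1,2\}^{n+1}$ is a choice of $s_i$ distinct walls from each $V_i$, such that chosen walls from different chains cross. By (∗), there is no grid of shape $(2,\dots,2)$.

Suppose there is no grid of shape $(2,s_1,\dots,s_n)$. Delete from $V_0$ every wall that occurs in a grid of shape $(1,s_1,\dots,s_n)$.

**Claim.** If $x,y\in Y$ are separated by no remaining wall, then they are separated by at most $4^n$ of the walls just deleted.

For each deleted wall $w$ separating $x$ from $y$, choose a grid of shape $(1,s_1,\dots,s_n)$ containing it. List the other walls of this grid chain by chain, in order of inclusion. There are at most $2n$ of them, and none separates $x$ from $y$. For each position in the list, record whether the corresponding halfspace of the chain contains $x$.

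If the claim fails, two distinct walls $w,w'$ have the same record. At position $j$, let $u_j$ and $u_j'$ be the sides missing $x$ and $y$ in their two grids. These sides are nested, because the records agree. Let $v_j$ be the larger one. We check three things.

- *Each $v_j$ crosses $w$ and $w'$.* The wall $w$ cuts $u_j\subseteq v_j$, and it cuts $\{x,y\}\subseteq M\setminus v_j$. The same argument applies to $w'$.
- *If positions $i,j$ belong to different chains, then $v_i$ crosses $v_j$.* They intersect, and both miss $x$. An inclusion $v_i\subseteq v_j$ would give $u_i\subseteq u_j$ or $u_i'\subseteq u_j'$, according as $v_j=u_j$ or $v_j=u_j'$. Both are impossible. The reverse inclusion is excluded in the same way.
- *Two positions in one chain give distinct walls.* If their recorded values differ, exactly one of the resulting halfspaces of the chain contains $x$. If their recorded values agree, then after ordering the positions suitably, $u_i\subsetneq u_j$ and $u_i'\subsetneq u_j'$. Hence $v_i\subsetneq v_j$.

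So $w$, $w'$ and the $v_j$ form a grid of shape $(2,s_1,\dots,s_n)$. This contradiction proves the claim.

By the claim and (3), the deletion increases the bound on fibre diameters from $D$ to at most $(4^n+1)(D+1)$. It leaves no grid of shape $(1,s_1,\dots,s_n)$.

Apply this operation to each of the $n+1$ coordinates in turn. Afterwards there is no grid of shape $(1,\dots,1)$. Repeat for every choice of $n+1$ chains, noting that deleting walls never creates a grid. After at most $(n+1)\binom P{n+1}$ operations, we obtain $W'\subseteq W$ with no $n+1$ pairwise crossing walls. Its fibre diameters are bounded in terms of $n$ and $p$.

**Step 3: returning to $X$.** Let $Q$ be the cube complex with vertex set $Y/W'$. It has dimension at most $n$. The map $Y\to Y/W'$ is a surjective homomorphism, and it is a quasi-isometry by (3). So the composite of any section with $\lambda$ is a quasimorphism and a quasi-isometric embedding, with image coarsely dense in $\lambda Y$. All bounds depend only on $p,K,H,n,q$.

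Since $Y\subseteq\widehat A$, the set $\lambda Y$ lies within $r_0$ of $\operatorname{Hull}A$. Conversely, for $a_i\in A$ and $x\in X$, the point $\mu(a_1,\dots,a_\nu;x)$ is uniformly close to $\lambda m(a_1,\dots,a_\nu;x)\in\lambda Y$. ∎

### End of the proof of Theorem A(2)

Take balls in $M$ as in the definition of coarse injectivity, and round their radii up to integers. They are then convex and intersect pairwise. Fix one of them, $B$, and let $\mathcal C$ consist of the intersections of $B$ with finitely many of the others. By Helly's property these sets are nonempty. It suffices to find a point within $2L_0$ of all of them.

Start with $x_0\in C_0=B$. Given $x_0,\dots,x_i$, choose, if possible, $C_{i+1}\in\mathcal C$ with
$$C_{i+1}\subseteq C_i,\qquad\sigma\big(C_{i+1},\operatorname{conv}\{x_0,\dots,x_i\}\big)>L_0,$$
and then choose $x_{i+1}\in C_{i+1}$.

Suppose $x_k$ has been chosen. By Lemma 5.1 and Proposition 5.3, for each $i<k$ some member of $W(x_0,x_k)$ contains $x_0,\dots,x_i$ and misses $x_{i+1},\dots,x_k$. These members are distinct, so $k\le\frac{n(n+1)}2\operatorname{diam}B$.

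The process therefore stops. When it does, $Y=\operatorname{conv}\{x_0,\dots,x_k\}$ comes within $L_0$ of every member of $\mathcal C$. Step 1 above applies to any finite subset of $M$, so $Y$ is a finite union of fibres of diameter at most $L_0$. Since $\mathcal C$ is closed under finite intersections, a single fibre comes within $L_0$ of every member of $\mathcal C$. Any point of that fibre is as required. ∎

## 7. Lower bounds

**Lemma 7.1.** *Let $\Pi$ be a median algebra, let $\phi:\Pi\to\mathbb R$ be an $\varepsilon$-quasimorphism, and let $B\subset\Pi$ satisfy $1\le|B|\le2^j$. Then*
$$\phi(\operatorname{conv}B)\subseteq[\min\phi B-j\varepsilon,\ \max\phi B+j\varepsilon].$$

*Proof.* Every $z\in\operatorname{conv}(B_1\cup B_2)$ lies in the interval between $m(B_1;z)$ and $m(B_2;z)$. Induct on $j$. ∎

### Sharpness in Theorem B

**The space.** Let $\Lambda$ be the Cartesian product of a 5-cycle with the line $\mathbb Z$. It is a triangle-free graph. Write $\ell(v)\in\mathbb Z$ for the level of a vertex $v$.

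Let $X_0$ consist of the pairs $(t,x)$, with $t\in\mathbb Z$ and $x:V(\Lambda)\to\mathbb Z_{\ge0}$, such that:

- the support of $x$ is empty, a vertex, or an edge;
- $|t-\ell(v)|\le1$ whenever $x_v>0$.

These conditions are preserved by the coordinatewise median, and $X_0$ is connected by unit steps. With the $\ell^1$ metric it is therefore a median graph.

We check that $X_0$ has coarse median rank at most $2$. Let $F$ be a subalgebra generated by $p$ points. It has fewer than $2^p$ walls. Let $W$ consist of those that are induced by at least three coordinate walls of $X_0$. The fibres of $F\to F/W$ have diameter at most $2^{p+1}$, so it suffices to show that $F/W$ has rank at most $2$.

Suppose three walls of $W$ cross pairwise. Since $\Lambda$ has no triangle, one of them is induced only by $t$-walls, and hence by at least three $t$-walls. No two $t$-walls cross, so another of them is induced by an $x_v$-wall. But an $x_v$-wall crosses only two $t$-walls, a contradiction.

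Thus $X=X_0\times\mathbb Z^{n-2}$ has rank at most $n$. It contains an $n$-dimensional orthant, so its rank is exactly $n$.

**The finite sets.** Let $\Lambda_L$ be the part of $\Lambda$ on levels $0,\dots,L$. For an edge $e$ of $\Lambda_L$, let $\ell(e)$ be the lower level of its ends, and put $a_e=(\ell(e),R\mathbf 1_e)$, where $R$ is a large integer. Let
$$A=\big(\{(0,0),(L,0)\}\cup\{a_e:e\in E(\Lambda_L)\}\big)\times\{0,R\}^{n-2}.$$
Then $|A|=2^{n-2}(10L+7)$. It suffices to derive a contradiction from the assumption that, for some $\varepsilon<L/(2n+6)$ and every $R$, the set $A$ has an $\varepsilon$-approximation $(\Pi,\pi,\lambda)$ of rank at most $n$.

Every element of $\Pi$ is a term in $\pi A$ whose size is bounded in terms of $|A|$. So on $\lambda\Pi$, each coordinate other than $t$ stays within a distance of $\{0,R\}$ that is independent of $R$. For large $R$, rounding these coordinates gives homomorphisms $\Pi\to\{0,R\}$. We obtain walls $w_v$ for $v\in V(\Lambda_L)$, and $n-2$ walls $w_j'$ from the factors $\mathbb Z$.

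Let $A_0$ and $A_L$ be the parts of $A$ with $t=0$ and $t=L$. Each has at most $2^{n+2}$ points. By Lemma 7.1, $t\circ\lambda$ is at most $(n+3)\varepsilon$ on $\operatorname{conv}\pi A_0$, and at least $L-(n+3)\varepsilon$ on $\operatorname{conv}\pi A_L$. So some wall $w$ separates these two convex sets.

Colour each edge $e$ by the side of $w$ containing $\pi(a_e,0)$. Let $S$ be the set of vertices incident to both colours. Looking at the points of $\pi A$ shows that:

- $w$ crosses $w_v$ for every $v\in S$;
- $w_v$ crosses $w_{v'}$ whenever $v,v'$ are adjacent;
- each $w_j'$ crosses all the other walls we have named.

Since $\Pi$ has rank at most $n$, the set $S$ is independent.

Deleting an independent set from a 5-cycle leaves exactly one component that contains an edge, and this component has $2$, $4$ or $5$ vertices. Let $Z_i$ be this component on level $i$. All edges incident to $Z_i$ have the same colour.

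Suppose that no edge joins $Z_i$ to $Z_{i+1}$. Then they project to disjoint edges of the 5-cycle. The fifth vertex of the cycle is adjacent to both of these edges, so it belongs to $S$ on both levels. This contradicts independence.

Hence all the $Z_i$ have the same colour. But $Z_0$ and $Z_L$ have different colours, by the choice of $w$. This completes the proof of Theorem B. ∎

### Proof of Theorem D

We use the Riordan–Shannon counting argument for Boolean formulas. Let $p$ be even, and put $R=p/2$ and $\Omega=\{0,1\}^p$. Let $\mathcal D_0$ consist of $\emptyset$, $\Omega$ and the $p$ sets $\{\xi\in\Omega:\xi_i=1\}$. Let $\mathcal D_{j+1}$ consist of the majorities of triples from $\mathcal D_j$. Then $\mathcal D_{j+1}$ contains $\mathcal D_j$, as well as the pairwise unions and intersections of its members. Also $|\mathcal D_j|\le(p+2)^{3^j}$.

Define
$$X_p=\big\{x:\Omega\to\{0,\dots,R\}\ :\ \{x\ge t\}\in\mathcal D_{R-t}\text{ for }t=1,\dots,R\big\}.$$
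This set is closed under $\mu=(m-1)_+$, where $m$ is the pointwise median.

Let $X$ be the set of finitely supported sequences in $\prod_pX_p$, with the supremum metric and the coordinatewise operation $\mu$. Since $\mu$ is within $1$ of $m$, it is coarsely Lipschitz and satisfies the three median identities up to bounded error. By [NWZ, Theorem 3.1], $X$ is a coarse median space.

For $x,y\in X$, the points
$$\big(\max\{\min(x,y),\,x-j\}-2\big)_+,\qquad j=0,\dots,d(x,y),$$
lie in $X$. They form a path with steps at most $1$ from $(x-2)_+$ to $(\min(x,y)-2)_+$. The same holds with $x$ and $y$ exchanged, so $X$ is quasigeodesic.

Every monotone self-dual function $\Omega\to\{0,1\}$ is given by a median term; this is the standard description of the free median algebra [B3]. There are at least $2^{\binom p{p/2}/2}$ such functions, since one may choose freely from each complementary pair in the middle layer. For large $p$, this exceeds $(p+2)^{3^{p/2}}$. So some median term $f$ satisfies $f^{-1}(1)\notin\mathcal D_R$.

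Define $a_1,\dots,a_p\in X_p$ by $a_i(\xi)=R\xi_i$, and let $(\Pi,\pi,\lambda)$ be any $\varepsilon$-approximation of these points. Let $z$ be the $X_p$-component of $\lambda f(\pi a_1,\dots,\pi a_p)$.

For each $\xi\in\Omega$, monotonicity of $f$ and separation give
$$f(\pi a_1,\dots,\pi a_p)\in\operatorname{conv}\{\pi a_i:\xi_i=f(\xi)\}.$$
Composing $\lambda$ with evaluation at $\xi$ gives an $(\varepsilon+1)$-quasimorphism to $\mathbb R$. By Lemma 7.1,
$$|z(\xi)-Rf(\xi)|\le(\lceil\log_2p\rceil+1)(\varepsilon+1).$$
If the right-hand side were less than $R/2$, we would have $f^{-1}(1)=\{z\ge\lceil R/2\rceil\}\in\mathcal D_R$, a contradiction. Hence
$$\varepsilon\ge\frac{p}{4(\lceil\log_2p\rceil+1)}-1.$$
This gives the required bound for large even $p$, and therefore for all large $p$. By Theorem A(1), $X$ has infinite rank. ∎
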